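\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,url}
\usepackage[letterpaper,textheight=9in,textwidth=6.5in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\op}{o_P(1)}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\title{Tight Complexity Bounds for Linear Regression\\ with Random Access and Subquadratic Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We bound the number of training examples that must be read to fit a linear predictor when the data can be accessed in any order but does not fit in memory. The algorithm may be randomized, may choose each example adaptively, sees it exactly, and may compute anything, provided that it keeps $o(d^2)$ bits between reads. For ridge regression with $m=d$ examples and component condition number $\kappa$, we show that $\Omega(\sqrt{m\kappa}\log(1/\epsilon))$ reads are necessary as $m$ grows with $\kappa/m$ and $\epsilon$ fixed. Accelerated SVRG attains this bound, whereas $m$ reads suffice with unlimited memory. We obtain similar bounds without strong convexity and for the absolute loss. The proof is a round-elimination argument for general branching programs.
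\end{abstract}

\section{Introduction}
We study the cost of fitting a linear predictor to $m$ examples $(a_i,b_i)\in\R^d\times\R$:
\begin{equation}\label{eq:main}
\min_{x\in\mathcal X}\Big\{F(x):=\frac1m\sum_{i=1}^m f_i(x)\Big\},\qquad f_i(x)=\phi(\inner{a_i}{x}-b_i)+\frac\lambda2\norm{x}^2,
\end{equation}
where $\phi$ is the squared or the absolute loss and $\mathcal X$ is $\R^d$ or a ball. The examples are kept in read-only storage. The algorithm has $S$ bits of working memory and may call the oracle
\begin{equation}\label{eq:oracle}
h(i)=(a_i,b_i),
\end{equation}
which returns a whole example. It may choose $i$ however it likes, and it pays only for these calls, which we refer to as \emph{reads}.

Empirical risk minimization with linear predictors is the main application of SVRG \cite{SVRG}, accelerated SDCA \cite{ASDCA} and \textsc{Katyusha} \cite{Katyusha}. For $\gamma$-smooth and $\lambda$-strongly convex components, the last of these needs $O((m+\sqrt{m\gamma/\lambda})\log(1/\epsilon))$ reads. Woodworth and Srebro \cite{WS} proved that this is essentially optimal for general finite sums accessed through gradient and prox oracles. They left open whether a stronger oracle, such as full access to the components, would help. Moreover, their bound does not apply to \eqref{eq:main}. Their hard components have high rank, and the oracle reveals only a little of a component at a time. A component of \eqref{eq:main} consists of $d+1$ numbers, so after $m$ reads the whole problem has been seen.

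Solving \eqref{eq:main} after a single pass, however, seems to require storing the data. The natural question is whether the finite-sum rates are optimal among algorithms that do not store it. Sharan, Sidford and Valiant \cite[Section 1.1]{SSV} posed a version of this question. They asked for the tradeoff between memory, error and reads when $O(d)$ regression examples are kept in read-only storage, and noted that even a nontrivial gap between bounded and unbounded memory might be difficult to establish.

In this paper we prove such a gap, and for ridge regression we determine its size up to a constant factor. Table \ref{tab:main} summarizes the results.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.8}
\begin{tabular}{|c|c|c|c|c|}
\cline{2-5}
\multicolumn{1}{c|}{}&\multicolumn{2}{c|}{Absolute loss, $L$-Lipschitz}&\multicolumn{2}{c|}{Squared loss, $\gamma$-smooth}\\ \cline{2-5}
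\multicolumn{1}{c|}{}&$\norm x\le B$&$\lambda$-strongly convex&$\norm x\le B$&$\lambda$-strongly convex\\ \hline
Ratio $\chi$&$\frac{L^2B^2}{m\epsilon^2}$&$\frac{L^2}{m\lambda\epsilon}$&$\frac{\gamma B^2}{m\epsilon}$&$\frac{\gamma}{m\lambda}$\\ \hline
Upper, $O(d)$ numbers&$m\log\frac{\epsilon_0}\epsilon+\frac{\sqrt mLB}\epsilon$&$m\log\frac{\epsilon_0}\epsilon+\frac{\sqrt mL}{\sqrt{\lambda\epsilon}}$&$m\log\frac{\epsilon_0}\epsilon+\sqrt{\frac{m\gamma B^2}\epsilon}$&$\sqrt{\frac{m\gamma}\lambda}\log\frac1\epsilon$\\ \hline
Lower, $\delta md$ bits&$\frac{\sqrt mLB}{\epsilon\log\chi}$&$\frac{\sqrt mL}{\sqrt{\lambda\epsilon}\log\chi}$&$\sqrt{\frac{m\gamma B^2}\epsilon}$&$\sqrt{\frac{m\gamma}\lambda}\log\frac1\epsilon$\\ \hline
\end{tabular}
\caption{\small Reads needed for an $\epsilon$-suboptimal solution, up to absolute constants. Here $\epsilon_0$ bounds the initial suboptimality. In the last column, $\epsilon\le1/\chi$ is relative to the initial suboptimality. The upper bounds are known (Section \ref{sec:upper}). The lower bounds (Section \ref{sec:lower}) hold for each fixed large $\chi$ and all large $m=d$. The constant $\delta>0$ depends on $\chi$, and in the last column also on $\epsilon$.}\label{tab:main}
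\end{table}

\paragraph{On the power of full access} Gradients, proxes, Hessians and any other information about $f_i$ can be computed from \eqref{eq:oracle}. Our bounds therefore hold for every component oracle at once, and assume nothing about the form of the iterates.

\paragraph{On the power of adaptivity} The order of reads is also unrestricted. Our bounds cover cyclic passes, reshuffling, importance sampling and greedy selection, as well as methods that keep sketches, preconditioners or checksums of the data. For ridge regression, none of these improves on accelerated SVRG by more than a constant factor.

\paragraph{On the range of parameters} We fix the ratio $\chi$ of Table \ref{tab:main}, whose square root is essentially the number of passes over the data, and then take $m$ large. Any constant number of passes is covered. We do not give an explicit value of $\delta$, and we do not treat ratios that grow polynomially with $m$.

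\paragraph{Prior Lower Bounds} Earlier bounds restrict how the data is seen or used. Lan and Zhou \cite{Lan} require iterates in the span of past gradients, and Arjevani and Shamir \cite{AS} treat oblivious linear updates. For linear systems there are tight bounds on matrix-vector products \cite{BHSW,DEM}, but these do not let the algorithm inspect the rows. Memory-query tradeoffs for convex optimization \cite{MSSV,MNS} concern first-order oracles. The memory bounds for regression in \cite{SSV,DKS,OAI} concern streams in which an example cannot be revisited.

Our model is a general branching program. The method of Borodin and Cook \cite{BC}, applied to linear algebra by Abrahamson \cite{Abr}, requires an output larger than the memory, which is not the case here. Superlinear bounds for decision problems \cite{BJS,Ajtai,BSSV} find a large combinatorial rectangle on which the answer is constant, and so exploit the absence of short certificates. In contrast, a ridge regression solution can be verified in one pass with $O(d)$ numbers. We borrow from these works the idea of classifying inputs by the time windows in which they are read. We combine it with round elimination in the style of Nisan and Wigderson \cite{NW}. The recursion we follow comes from approximate message passing \cite{Bolt,BM}, and Lemma \ref{lem:marginal} is a Gaussian analogue of the density-restoring step in lifting theorems \cite{GPW}. Square Gaussian matrices were used as hard instances in \cite{BHSW}.

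\paragraph{Notation and Definitions} An algorithm with $S$ bits and $T$ reads has a state in $\{0,1\}^S$, initially fixed. At each of $T$ steps it chooses an index as a function of its state, and then a new state as a function of the old state and the example. Its output $\hat x\in\mathcal X$ is a function of the final state. These functions are arbitrary measurable maps, and may depend on the step number, the problem parameters and an unlimited random string.

We write $\norm\cdot$ for the Euclidean and operator norms, $x^*$ for a minimizer of $F$, and $A$ for the matrix with rows $a_i$. For $U\subseteq[m]$, we obtain $y|_U$ from $y$, and $A_U$ from $A$, by zeroing the coordinates or rows outside $U$. We put $A_{-U}=A_{[m]\setminus U}$. A subspace and the orthogonal projection onto it share a symbol. Limits are taken as $m\to\infty$, ``whp'' means with probability tending to one, and $\op$ is a quantity tending to zero in probability.

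\section{Optimizing with Small Memory}\label{sec:upper}
The upper bounds in Table \ref{tab:main} are those surveyed in \cite{WS}. For smooth and strongly convex components they are attained by \textsc{Katyusha} \cite{Katyusha}. It keeps a few iterates, a snapshot and the full gradient at the snapshot, for $O(d)$ numbers in all. The other three follow by regularizing and by smoothing each component with its prox \cite{AH}, neither of which needs more than $O(d)$ additional numbers. As usual, these analyses count real numbers. Our lower bounds permit any $o(d)$ bits for each of them.

An algorithm that can store all $m(d+1)$ numbers needs only $m$ reads. Some restriction on memory is therefore necessary for any larger lower bound.

\section{How Far an Adaptive Algorithm Can Get}\label{sec:key}
A chain in which each example supplies one link is easy under random access, because the links can be read in order. We need an instance in which every example is used many times. Let $d=m$, let $A$ have independent $\mathcal N(0,1/m)$ entries, and let $b=m^{-1/2}(1,\dots,1)$. Define
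\begin{equation}\label{eq:cheb}
v_0=0,\quad w_1=b,\qquad v_j=A^\top w_j-v_{j-1},\qquad w_{j+1}=Av_j-w_j .
\end{equation}
The vectors $v_j$ are asymptotically orthonormal, and the ridge regression solution is a slowly decaying combination of them. They play the role of the hidden chain in \cite{WS}. Our central result is that each pass reveals only a constant number of them.

\begin{theorem}\label{thm:key}
There is an absolute constant $c_0>0$ such that the following holds for every fixed integer $\ell\ge1$. For any sequence of deterministic algorithms with $o(m^2)$ bits and at most $c_0\ell m$ reads, the output on $(A,b)$ satisfies
\[
|\inner{\hat x}{v_\ell}|\le\big(32\cdot2^{-\ell}+\op\big)\norm{\hat x}.
\]
\end{theorem}

We outline the argument here and give the proof in Appendices \ref{app:prelim}--\ref{app:key}. For sets $U_1,\dots,U_\ell\subseteq[m]$, restrict the $j$th step of \eqref{eq:cheb} to the rows in $U_j$:
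\begin{equation}\label{eq:walk}
u_0=0,\quad y_1=b,\qquad u_j=A^\top(y_j|_{U_j})-\frac{|U_j|}m u_{j-1},\qquad y_{j+1}=Au_j-y_j|_{U_j}.
\end{equation}
Write $\Phi(U_1,\dots,U_\ell)=u_\ell$. This map is additive in each argument over disjoint unions, and $\Phi([m],\dots,[m])=v_\ell$. Thus $v_\ell$ is a sum over walks $(i_1,\dots,i_\ell)$ through the rows. The walks that the algorithm could have followed, by reading their rows in order, have exponentially small total norm. The main task is to show that the algorithm knows nothing about the rest.

Call a random vector $u$ \emph{hidden from} a random variable $Z$ if
\[
\max_{\xi\in\Xi}|\inner\xi u|=\op
\]
for every list $\Xi$ of $e^{o(m)}$ vectors of norm at most one that is computed from $Z$. (The bound on the length of the list is deterministic.)

\begin{proposition}\label{prop:walk}
Fix $\ell$ and $p$, and consider deterministic algorithms with $o(m^2)$ bits and $T\le pm$ reads. Let $0=t_0\le t_1\le\dots\le t_\ell=T$ be deterministic times. Suppose that each $U_j$ is determined by the indices read up to time $t_j$, and contains no row read during $(t_{j-1},t_j]$. Then $\Phi(U_1,\dots,U_\ell)$ is hidden from the final state.
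\end{proposition}

The proof shows by induction that $u_j$ is hidden at time $t_j$. It must overcome two difficulties.

First, the state may mix different rows, so that what is stored about one set of rows can be decoded using another. We cut time into short windows and classify rows by the windows in which they were read. Two classes that never share a window are conditionally independent. The contribution of one class to $u_j$ is therefore unrelated to whatever was stored about the other. Pairs of classes that do share a window contribute little, by the restricted isometry property.

Second, the algorithm may decide what to read next as a function of $u_j$. This could bias the unread rows, and there are too many read patterns for a union bound. We use conservation of energy instead. Any ability to predict $\inner{a_i}{u_j}$ can only increase its second moment. But the sum of these second moments over a class is no larger than for fresh Gaussian rows, so no prediction is possible.

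\section{Lower Bounds for Randomized Algorithms}\label{sec:lower}
Throughout this section $d=m$, and $c>0$ and $\chi_0$ are absolute constants. An algorithm \emph{finds} a point with a given property if it outputs one with probability at least $1/10$ on every problem in the stated class. The proofs are in Appendix \ref{app:lower}.

\subsection{Smooth Components}
Take $\phi(s)=s^2/2$, so that $f_i$ is $\gamma$-smooth when $\norm{a_i}^2+\lambda\le\gamma$. The ridge solution has coefficient $\pm q^j$ along $v_j$, where $1-q$ is of order $\sqrt{m\lambda/\gamma}$. Missing all but the first $\ell$ of these directions costs a relative error of about $q^\ell$.

\begin{theorem}\label{thm:ridge}
For any $\chi\ge\chi_0$ and $0<\epsilon\le1/4$ there are $\delta>0$ and $m_0$ such that the following holds whenever $m\ge m_0$ and $\gamma/\lambda=\chi m$. For problem \eqref{eq:main} with the squared loss, $\gamma$-smooth components and $\mathcal X=\R^d$, any randomized algorithm with $\delta md$ bits needs at least
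\[
c\,\sqrt{\frac{m\gamma}\lambda}\,\log\frac1\epsilon
\]
reads to find $\hat x$ with $\norm{\hat x-x^*}\le\epsilon\norm{x^*}$. If $\epsilon\le1/\chi$, the same bound holds for finding $\hat x$ with $F(\hat x)-F(x^*)\le\epsilon\,(F(0)-F(x^*))$.
\end{theorem}

In particular, with $o(d^2)$ bits no constant number of passes achieves vanishing error. Ridge regression is ordinary least squares with $2d$ examples, so this gives a gap of the kind requested in \cite{SSV}. Without strong convexity we obtain:

\begin{theorem}\label{thm:ls}
For any $\chi\ge\chi_0$ there are $\delta>0$ and $m_0$ such that the following holds whenever $m\ge m_0$ and $\gamma B^2/\epsilon=\chi m$. For problem \eqref{eq:main} with the squared loss, $\lambda=0$, $\gamma$-smooth components and $\mathcal X=\{\norm x\le B\}$, any randomized algorithm with $\delta md$ bits needs at least $c\sqrt{m\gamma B^2/\epsilon}$ reads to find an $\epsilon$-suboptimal point.
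\end{theorem}

\subsection{Non-Smooth Components}
For $\phi(s)=|s|$ we use the same data, and lose a factor of $\log\chi$ in passing from squared to absolute residuals.

\begin{theorem}\label{thm:lad}
For any $\chi\ge\chi_0$ there are $\delta>0$ and $m_0$ such that the following holds for $m\ge m_0$. Consider problem \eqref{eq:main} with the absolute loss and components that are $L$-Lipschitz on $\mathcal X=\{\norm x\le B\}$. Any randomized algorithm with $\delta md$ bits needs at least $cm\sqrt\chi/\log\chi$ reads to find an $\epsilon$-suboptimal point in each of these cases:
\begin{enumerate}
\item[(a)] $\lambda=0$ and $L^2B^2/\epsilon^2=\chi m$;
\item[(b)] $\lambda>0$, $L^2/(\lambda\epsilon)=\chi m$ and $B=\sqrt{2\epsilon/\lambda}$.
\end{enumerate}
\end{theorem}

\paragraph{Remark:} The hardness does not come from infinite precision. Rounding the data to $O(\log m)$ bits per entry perturbs $A$ and $b$ by $o(1)$, which the proofs tolerate. An algorithm for rounded data can be run by rounding each example as it is read.

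\section{Conclusion}
The rate $\sqrt{m\gamma/\lambda}\log(1/\epsilon)$ was known to be optimal for finite sums whose components are concealed by an oracle. We have shown that it remains optimal for ridge regression when nothing is concealed and the order of access is free, as long as memory is subquadratic.

The main open problem is quantitative. Our induction yields no useful dependence of $\delta$ on the number of passes. One would like the same bound with $d^{2-\eta}$ bits, for fixed $\eta>0$, and polynomially many passes. For problems whose output fits in memory, that would go far beyond the branching program bounds of \cite{BSSV}. It would also be good to remove the factor $\log\chi$ for the absolute loss.

\appendix
\section{Gaussian rows and hidden vectors}\label{app:prelim}
All objects below are sequences indexed by $m$, which may range over any infinite set. The parameters $\ell,p,\eta,\beta,\alpha,D$ do not depend on $m$. We write $\Gamma=\mathcal N(0,I/m)$ for the law of a row and $\zeta$ for an independent standard Gaussian.

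\begin{lemma}\label{lem:gauss}
We have $\E\norm A^4=O(1)$, and whp $\norm A\le3$ and $\max_i\norm{a_i}^2\le3/2$. For fixed $0<\alpha\le1$, whp every principal submatrix of $AA^\top-I$ with at most $\alpha m$ rows has norm at most $\rho(\alpha):=15\sqrt{\alpha\log(e/\alpha)}$.
\end{lemma}
\begin{proof}
By \cite[Theorem II.13]{DS}, the singular values of any fixed $r$ rows are within $\sqrt{r/m}+t$ of $1$, except with probability $2e^{-mt^2/2}$. The cases $r=m$ and $r=1$ give the first sentence. For the second, take $t=2\sqrt{\alpha\log(e/\alpha)}$ and a union bound over at most $(e/\alpha)^{\alpha m}$ sets. The singular values are then within $\rho(\alpha)/5\le3$ of $1$, so their squares are within $\rho(\alpha)$ of $1$.
\end{proof}

\begin{lemma}\label{lem:hidden}
\begin{enumerate}
\item[(i)] A sum of boundedly many vectors hidden from $Z$ is hidden from $Z$ and from every function of $Z$.
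\item[(ii)] If for every $\eta>0$ some $u'$ hidden from $Z$ has $\limsup\PP(\norm{u-u'}>\eta)\le\eta$, then $u$ is hidden from $Z$.
\item[(iii)] If $u$ is hidden from $Z$, then for every $\eta>0$ there is $\beta>0$ with the following property. Any list of at most $e^{\beta m}$ subspaces $Q$ of dimension at most $\beta m$, computed from $Z$, has $\limsup\PP(\max_Q\norm{Qu}>\eta)\le\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) are immediate. If (iii) fails for $\eta$, there are $m_1<m_2<\cdots$ and, at $m=m_r$, a list with $\beta=1/r$ for which the probability exceeds $\eta$. Replace each subspace by a $1/2$-net of its unit sphere, of size at most $5^{m/r}$. This gives lists of $e^{o(m)}$ vectors that violate the definition of hiding.
\end{proof}

The next lemma says that a row about which little is known has nearly full variance outside a small subspace.

\begin{lemma}\label{lem:marginal}
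For every $\eta>0$ there are $M,\omega>0$ such that the following holds with $\psi(s)=\min(s^2,M)$. For any law $\nu$ on $\R^m$ there is a subspace $Q$ of dimension at most $\KL(\nu\|\Gamma)/\omega$ with
\[
\E_{a\sim\nu}\,\psi(\sqrt m\inner av)\ge\norm{v-Qv}^2-\eta\qquad\text{for all }\norm v\le2 .
\]
\end{lemma}
\begin{proof}
Choose $M$ so that $\E\psi(s\zeta)\ge s^2-\eta/2$ for $0\le s\le2$, and let $\omega=\eta^2/(2M^2)$. Start with $Q=\{0\}$. While there is a unit vector $e\perp Q$ for which the law of $(Qa,\sqrt m\inner ae)$ has divergence more than $\omega$ from that of $(Qa,\zeta)$, add $e$ to $Q$. By the chain rule, each addition raises the divergence of $Qa$ from its law under $\Gamma$ by more than $\omega$. This gives the dimension bound. The divergence is lower semicontinuous in $e$, so candidates may be taken from a countable dense set, and $Q$ depends measurably on $\nu$.

At termination write $v=Qv+se$ with $e\perp Q$ a unit vector and $s\ge0$. By Pinsker's inequality,
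\[
\E\psi(\sqrt m\inner av)\ge\E\psi(\sqrt m\inner{Qa}v+s\zeta)-\eta/2 .
\]
Since $\psi$ is even and nondecreasing in the absolute value of its argument, shifting a centered Gaussian can only increase the expectation. The right side is thus at least $s^2-\eta$.
\end{proof}

\section{One step of the induction}
For $V\subseteq[m]$ let $\Delta_V=A_V^\top A_V-\frac{|V|}mI$.

\begin{lemma}\label{lem:core}
Let $\Pi$ be a function of $A$ taking at most $e^{o(m^2)}$ values, and let $C$ and $P$ be disjoint sets of rows determined by $\Pi$. Assume the following.
\begin{enumerate}
\item[(a)] Each event $\{\Pi=\pi\}$ is the intersection of an event that does not depend on the rows in $P$ and one that does not depend on the rows in $C$.
\item[(b)] The vector $u$ is a function of $(\Pi,A_{-P})$, is whp bounded in norm by a constant, and is hidden from $(\Pi,A_{-C})$.
\item[(c)] A deterministic procedure is given $(\Pi,A_{-P})$, adaptively reads rows of $P$ one at a time, and halts. The set $V$ consists of the rows of $P$ that it did not read.
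\end{enumerate}
Then $\Delta_Vu$ is hidden from $(\Pi,V,A_{-V})$.
\end{lemma}
\begin{proof}
Dividing by $\max(1,\norm u)$, we may assume $\norm u\le1$. Let $\Xi$ be a list of $e^{o(m)}$ vectors of norm at most one computed from $(\Pi,V,A_{-V})$. We may assume that it contains $0$ and is closed under negation.

Let $P'\subseteq P$ be determined by $\Pi$. Given $\Pi=\pi$ and $A_{-P'}$, the rows in $P'$ are Gaussian conditioned on $\{\Pi=\pi\}$. By (a), \emph{this conditional law does not depend on the rows in $C$}. Its divergence from the Gaussian law is $\log(1/p_\pi)$, where $p_\pi=\PP(\Pi=\pi\mid A_{-P'(\pi)})$. Each value $\pi$ contributes at most $1$ to $\E[1/p_\Pi]$. By Jensen's inequality,
\begin{equation}\label{eq:budget}
\E\log(1/p_\Pi)=o(m^2).
\end{equation}

\emph{Step 1: no part of $P$ has too little energy.} We claim that for each fixed $0<\theta\le1$,
\begin{align}
\norm{A_{P\setminus V}u}^2&\ge\tfrac{|P\setminus V|}m\norm u^2-\op,\label{eq:low1}\\
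\norm{A_V(u+\theta\xi)}^2&\ge\tfrac{|V|}m\big(\norm u^2+2\theta\inner u\xi\big)-\op\qquad\text{uniformly over }\xi\in\Xi.\label{eq:low2}
\end{align}
Fix $\eta>0$. Take $M,\omega,\psi$ from Lemma \ref{lem:marginal}, and take $\beta$ from Lemma \ref{lem:hidden}(iii) applied to $u$ and $(\Pi,A_{-C})$. Partition $[m]$ into a constant number $s$ of blocks, each of size at most $\beta m/2$. Order the rows of $P$ as the procedure reads them, followed by the rows of $V$ in increasing order.

For a block $\Lambda$, consider an observer who is given $\Pi$ and all rows outside $P\cap\Lambda$, and who then sees the rows of $P\cap\Lambda$ in this order. The observer knows $u$ and can simulate the procedure. It therefore knows which row comes next and whether that row is in $V$. If it is, the observer also knows $V$ and $A_{-V}$, and hence $\Xi$.

Suppose the observer has seen the set $J$ and the next row is $i$. This event is determined by what has been seen. So the conditional law of $a_i$ is its law $\nu_{J,i}$ given $\Pi$ and the rows outside $(P\cap\Lambda)\setminus J$. Let $Q_{J,i}$ be the subspace that Lemma \ref{lem:marginal} assigns to $\nu_{J,i}$. Over all blocks there are at most $m2^{\beta m/2}\le e^{\beta m}$ pairs $(J,i)$, and every $Q_{J,i}$ is a function of $(\Pi,A_{-C})$. Call a pair \emph{good} if $\KL(\nu_{J,i}\|\Gamma)\le\omega\beta m$, in which case $\dim Q_{J,i}\le\beta m$. By the choice of $\beta$, with probability at least $1-\eta-o(1)$,
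\begin{equation}\label{eq:flat}
\norm{Q_{J,i}u}\le\eta\qquad\text{for all good pairs.}
\end{equation}

The density of $\nu_{J,i}$ with respect to $\Gamma$ is the ratio of the conditional probabilities of $\{\Pi=\pi\}$ after and before $a_i$ is seen. Along the observer's order these ratios multiply to $1/p_\Pi$, with $P'=P\cap\Lambda$. By \eqref{eq:budget}, the divergences encountered have expected sum $o(m^2)$. Hence the expected number of steps at pairs that are not good, summed over the $s$ blocks, is $o(m)$.

For any subspace $Q$ and $\norm\xi\le1$,
\[
\norm{(I-Q)(u+\theta\xi)}^2\ge\norm u^2+2\theta\inner u\xi-3\norm{Qu}.
\]
So under \eqref{eq:flat}, at each good step the conditional expectation of $\psi(\sqrt m\inner{a_i}{u+\theta\xi})$ is at least $\norm u^2+2\theta\inner u\xi-4\eta$. Here we take $\xi=0$ on the rows of $P\setminus V$, and on the rows of $V$ we take the entry of $\Xi$ at a fixed position. In both cases $\xi$ is known to the observer. At the other steps the expectation is nonnegative.

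The terms lie in $[0,M]$. By Azuma's inequality, their sum over $(P\setminus V)\cap\Lambda$, or over $V\cap\Lambda$, falls below the sum of the conditional expectations by more than $\eta m/s$ with probability at most $\exp(-\eta^2m/(2s^2M^2))$. This allows a union bound over the blocks and the $e^{o(m)}$ positions in $\Xi$. Summing over blocks and using $\psi(t)\le t^2$, we find that \eqref{eq:low1} and \eqref{eq:low2} hold with error $6\eta$ with probability at least $1-\eta-o(1)$. Since $\eta$ was arbitrary, the claim follows.

\emph{Step 2: the total energy is not too large.} Let $X=\norm{A_Pu}^2-\frac{|P|}m\norm u^2$. We claim that $X=\op$. Fix $0<\eta\le1$ and let $\Sigma=\E[A_P^\top A_P\mid\Pi,A_{-P}]$. Let $Q$ be spanned by the eigenvectors of $\Sigma$ with eigenvalue above $|P|/m+\eta$, and let $r=\dim Q$. Then $Q$ is a function of $(\Pi,A_{-C})$.

Under the Gaussian law, $m\norm{A_PQ}_F^2$ is chi-squared with $r|P|$ degrees of freedom. Under the conditional law its mean is at least $r(|P|+\eta m)$. Apply the Donsker--Varadhan inequality to $\eta/4$ times this variable. The divergence of the conditional law is at least
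\[
\frac\eta4r(|P|+\eta m)+\frac{r|P|}2\log\Big(1-\frac\eta2\Big)\ge\frac{r\eta^2m}8 .
\]
By \eqref{eq:budget}, $\E r=o(m)$, and Lemma \ref{lem:hidden}(iii) gives $\norm{Qu}=\op$. Now
\[
\norm{A_Pu}^2\le\norm{A_P(u-Qu)}^2+3\norm A^2\norm{Qu}.
\]
The last term has expectation $o(1)$ by Lemma \ref{lem:gauss}. Since $u-Qu$ is a function of $(\Pi,A_{-P})$, the first term on the right has conditional expectation at most $(|P|/m+\eta)\norm u^2$. Thus $\limsup\E X\le0$.

On the other hand $X\ge-1$, and adding \eqref{eq:low1} to \eqref{eq:low2} with $\xi=0$ shows that $X\ge-\op$. The negative part of $X$ therefore tends to zero in mean, and then so does the positive part.

\emph{Step 3: conclusion.} Step 2 and \eqref{eq:low1} give $\norm{A_Vu}^2\le\frac{|V|}m\norm u^2+\op$. Subtracting this from \eqref{eq:low2} yields, uniformly over $\xi\in\Xi$,
\[
2\theta\inner\xi{\Delta_Vu}+\theta^2\norm A^2\ge-\op .
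\]
As $\Xi$ is closed under negation, $\max_\xi|\inner\xi{\Delta_Vu}|\le5\theta+\op$. Finally, $\theta$ is arbitrary.
\end{proof}

\section{Proof of Proposition \ref{prop:walk}}
Let $z_j=y_j|_{U_j}$ and $z_0=-b$, so that $y_j=Au_{j-1}-z_{j-1}$ for all $j\ge1$. When $\norm A\le3$, all vectors in \eqref{eq:walk} are bounded by a constant depending only on $\ell$. The constants in $O(\cdot)$ below depend only on $\ell$ and $p$. For $U\subseteq U_j$ define
\[
u_j^U=A^\top(y_j|_U)-\frac{|U|}mu_{j-1}.
\]
This is additive in $U$, and $u_j^{U_j}=u_j$.

\subsection{The transcript}
Choose integers $n\to\infty$ so slowly that $n(S+m\log m)=o(m^2)$. Cut the reads into $O(n)$ \emph{slots} of at most $\lceil m/n\rceil$ consecutive reads, with a cut at every $t_j$. The \emph{record} of a slot consists of the indices read in it and the state at its end. Its \emph{support} is the set of these indices.

We add further records, which the algorithm does not see. Partition $[m]$ into $n$ fixed \emph{groups} of size at most $\lceil m/n\rceil$. For $1\le j<\ell$ and each group $G$, the \emph{stage-$j$ record} with support $G$ consists of $z_j|_G$ and $A^\top(z_j|_G)$. These can be computed from $U_j$, $u_{j-1}$, $z_{j-1}$ and the rows in $G$. To make the record discrete, we use the values of $u_{j-1}$ and $z_{j-1}$ obtained from the earlier stages, and round each coordinate to the nearest multiple of $m^{-3}$ in $[-m,m]$. By induction, when $\norm A\le3$, the sets $U_1,\dots,U_j$ and the records of stages $1,\dots,j$ determine $u_j$ and $z_j$ up to error $o(1)$.

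Let $\Pi_j$ consist of the slot records up to time $t_j$ and the records of all stages before $j$. It determines $U_1,\dots,U_j$, and each stage-$j$ record is a function of $\Pi_j$ and the rows in its support. All records together occupy $o(m^2)$ bits. They also have the following property:
\begin{quote}
(R) Once the values of the preceding records are fixed, the event that a record takes a given value depends only on the rows in the corresponding support.
\end{quote}

\subsection{The induction}
We prove two statements for $j=1,\dots,\ell$.
\begin{enumerate}
\item[(H$_j$)] For every $U\subseteq U_j$ determined by $\Pi_j$, the vector $u_j^U$ is hidden from $(\Pi_j,A_{-U})$.
\item[(D$_j$)] For every $\eta>0$ there is $\beta>0$ with $\limsup\PP\big(\max_{|N|\le\beta m}\norm{y_j|_N}>\eta\big)\le\eta$.
\end{enumerate}
The proposition follows from (H$_\ell$) with $U=U_\ell$, because $\Pi_\ell$ contains the final state.

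\paragraph{Base case.} (D$_1$) holds because $y_1=b$. The rows in $U\subseteq U_1$ are unread at time $t_1$. Given $(\Pi_1,A_{-U})$, the vector $u_1^U$ is therefore centered Gaussian with covariance at most $I/m$. A union bound gives (H$_1$).

\paragraph{(H$_j$) implies (D$_{j+1}$).} Partition $[m]$ into $s\ge2$ fixed blocks of size at most $2m/s$. On a block $\Lambda$,
\[
y_{j+1}|_\Lambda=\sum_{\Lambda'\ne\Lambda}A_\Lambda u_j^{U_j\cap\Lambda'}+\Big[\big((AA^\top-I)(z_j|_\Lambda)\big)\big|_\Lambda-\frac{|U_j\cap\Lambda|}mA_\Lambda u_{j-1}\Big].
\]
The bracketed vectors have disjoint supports. By Lemma \ref{lem:gauss}, whp their sum has norm $O(\rho(2/s)+1/s)$, which is below $\eta/2$ for large $s$. Fix such an $s$.

For $N\subseteq[m]$, let $Q_N$ be the span of the rows in $N\cap\Lambda$. Then $\norm{A_{N\cap\Lambda}u_j^{U_j\cap\Lambda'}}\le\norm A\norm{Q_Nu_j^{U_j\cap\Lambda'}}$. For $|N|\le\beta m$ these spans form a list of at most $(e/\beta)^{\beta m}$ subspaces of dimension at most $\beta m$, computed from rows outside $\Lambda'$. Apply (H$_j$) and Lemma \ref{lem:hidden}(iii) with $\eta/(6s^2)$ to each of the fewer than $s^2$ pairs of blocks. This proves (D$_{j+1}$).

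\paragraph{(H$_j$), (D$_j$) and (D$_{j+1}$) imply (H$_{j+1}$).} Let $V\subseteq U_{j+1}$ be determined by $\Pi_{j+1}$. Fix an integer $D$ and $0<\alpha\le1$, to be chosen later.

Merge consecutive slots up to time $t_j$ into \emph{windows} of at most $\alpha m$ reads. Within each of the stages $1,\dots,j$, likewise merge the groups into windows of at most $\alpha m$ rows. This can be done deterministically, with a number $W$ of windows that does not depend on $m$. Let $I_w$ be the union of the supports in window $w$. These sets are determined by $\Pi_j$, and $\sum_w|I_w|\le(p+\ell)m$.

The \emph{signature} of row $i$ is $\sigma(i)=\{w:i\in I_w\}$. It is nonempty, since every row belongs to a group. Call a row \emph{heavy} if $|\sigma(i)|>D$ and \emph{light} otherwise. The set $H$ of heavy rows has size at most $(p+\ell)m/D$. Below, $\sigma$ and $\tau$ range over nonempty subsets of $[W]$ of size at most $D$, and $P_\tau$ is the set of rows with signature $\tau$.

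\smallskip
\emph{Disjoint signatures.} Suppose $\sigma\cap\tau=\emptyset$. We apply Lemma \ref{lem:core} with $C=U_j\cap P_\sigma$ and $P=P_\tau$. We let $\Pi$ consist of $\Pi_j$ and the stage-$j$ records in windows outside $\sigma$.
\begin{itemize}
\item Records in windows outside $\tau$ have supports that avoid $P$. Records in windows of $\tau$ have supports that avoid $C$. Together with (R), this gives (a).
\item The stage-$j$ records included in $\Pi$ are functions of $(\Pi_j,A_{-C})$. So (H$_j$) shows that $u_j^C$ is hidden from $(\Pi,A_{-C})$. Up to an error $\op$, the vector $u_j^C$ is a function of $\Pi_j$ and $A_C$. Taking this function as $u$ gives (b).
\item The procedure first computes the remaining stage-$j$ records. Their windows lie in $\sigma$, so this uses no row of $P$. It then runs the algorithm from time $t_j$ to time $t_{j+1}$, reading rows of $P$ as they are requested. It now knows $\Pi_{j+1}$ and $V$, and by the hypothesis on $U_{j+1}$ it has read no row of $V\cap P$. It reads the rest of $P\setminus V$ and halts. This gives (c), with unread set $V\cap P$.
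\end{itemize}
The pair $(\Pi_{j+1},A_{-V})$ is a function of $\Pi$, $V\cap P$ and $A_{-(V\cap P)}$. Hence $\Delta_{V\cap P_\tau}u_j^{U_j\cap P_\sigma}$ is hidden from $(\Pi_{j+1},A_{-V})$. Summing over the boundedly many pairs, so is
\[
\bar u=\sum_\tau\Delta_{V\cap P_\tau}\bar u_\tau,\qquad\text{where}\quad\bar u_\tau=\sum_{\sigma:\,\sigma\cap\tau=\emptyset}u_j^{U_j\cap P_\sigma}.
\]

\smallskip
\emph{The remaining terms.} We show that $\bar u$ is close to $u_{j+1}^V$. Let $N_\tau$ be the set of light rows in $U_j$ whose signature meets $\tau$. Then $|N_\tau|\le D\alpha m$ and
\[
u_j-\bar u_\tau=u_j^{U_j\cap H}+u_j^{N_\tau}.
\]
Put $\beta=(p+\ell)/D+D\alpha$ and
\[
e_\beta=\beta+\max_{|N|\le\beta m}\big(\norm{y_j|_N}+\norm{y_{j+1}|_N}\big).
\]
Whp, the vectors $u_j^{U_j\cap H}$, $u_j^{N_\tau}$ and $y_{j+1}|_H$ all have norm $O(e_\beta)$.

Define $\bar y$ by $\bar y(i)=\inner{a_i}{\bar u_\tau}$ for $i\in P_\tau$, and $\bar y(i)=0$ for $i\in H$. Then
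\begin{equation}\label{eq:err}
u_{j+1}^V-\bar u=A^\top\big((y_{j+1}-\bar y)|_V\big)-\frac{|V\cap H|}mu_j-\sum_\tau\frac{|V\cap P_\tau|}m(u_j-\bar u_\tau).
\end{equation}
The last two terms are $O(e_\beta)$. To bound the first, note that a row $i\in P_\tau$ belongs to $N_\tau$ exactly when it belongs to $U_j$. Therefore, for $i\in P_\tau$,
\begin{equation}\label{eq:rowerr}
y_{j+1}(i)-\bar y(i)=\inner{a_i}{u_j^{U_j\cap H}}-\frac{|N_\tau|}m\inner{a_i}{u_{j-1}}+(Yz_j)(i).
\end{equation}
Here $Y$ agrees with $AA^\top-I$ on pairs of light rows whose signatures meet, and is zero elsewhere. As vectors indexed by the light rows, the first two terms of \eqref{eq:rowerr} have norm $O(e_\beta)$.

For nonempty $\varsigma\subseteq[W]$, let $I_\varsigma$ be the set of light rows whose signature contains $\varsigma$. By inclusion and exclusion, $Y$ is the sum over $\varsigma$, with sign $(-1)^{|\varsigma|+1}$, of the principal submatrix of $AA^\top-I$ on $I_\varsigma$. Each $I_\varsigma$ has at most $\alpha m$ rows, and each row lies in fewer than $2^D$ of these sets. By Lemma \ref{lem:gauss} and Cauchy--Schwarz, whp for all $y,z$,
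\[
|\inner y{Yz}|\le\rho(\alpha)\sum_\varsigma\norm{y|_{I_\varsigma}}\,\norm{z|_{I_\varsigma}}\le2^D\rho(\alpha)\norm y\norm z .
\]
Combining these bounds in \eqref{eq:err}, whp
\[
\norm{u_{j+1}^V-\bar u}=O\big(e_\beta+2^D\rho(\alpha)\big).
\]
Given $\eta>0$, choose first $D$ large and then $\alpha$ small. By (D$_j$) and (D$_{j+1}$), the right side is then at most $\eta$ with probability at least $1-\eta-o(1)$. Lemma \ref{lem:hidden}(ii) gives (H$_{j+1}$). \qed

\section{Proof of Theorem \ref{thm:key}}\label{app:key}
Choose $\alpha_0>0$ with $\rho(2\alpha_0)+96\alpha_0\le1/8$, and let $c_0=\alpha_0/2$. Cut the reads into $\ell$ consecutive \emph{phases} of at most $\alpha_0m$ reads each. For $r\le r'$, let $N(r,r')$ be the set of rows not read in phases $r,\dots,r'$, and let $N(r,r-1)=[m]$. Put
\[
R(r,r')=N(r,r'-1)\setminus N(r,r').
\]
All rows of $R(r,r')$ are read in phase $r'$. For each $r$, the set $[m]$ is the disjoint union of $N(r,\ell)$ and the sets $R(r,r')$ with $r\le r'\le\ell$.

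Expand the arguments of $v_\ell=\Phi([m],\dots,[m])$ from left to right, starting with $r_0=1$ and stopping as soon as a set $N(r,\ell)$ is chosen. This writes $v_\ell$ as a sum of boundedly many terms of two kinds:
\begin{align}
&\Phi\big(R(r_0,r_1),\dots,R(r_{j-2},r_{j-1}),\,N(r_{j-1},\ell),\,[m],\dots,[m]\big),&&1\le j\le\ell,\label{eq:late}\\
&\Phi\big(R(r_0,r_1),\dots,R(r_{\ell-1},r_\ell)\big),&&\label{eq:causal}
\end{align}
where $1=r_0\le r_1\le\cdots\le\ell$.

\paragraph{The terms \eqref{eq:late} are hidden.} Write each $R$ as a difference of two sets $N$. Then \eqref{eq:late} is a signed sum of terms with
\[
U_s=N(r_{s-1},e_s)\ \ (s\le j),\qquad U_s=[m]\ \ (s>j),
\]
where $e_s\in\{r_s-1,r_s\}$ for $s<j$ and $e_j=\ell$. For $s\le j$, let $t_s$ be the end of phase $\max(e_1,\dots,e_s)$, where phase $0$ ends at time $0$. For $s>j$, let $t_s=T$.

Each $U_s$ is determined by time $t_s$. If $t_s>t_{s-1}$, then $s\le j$ and $t_s$ is the end of phase $e_s$. Also, $t_{s-1}$ is no earlier than the end of phase $r_{s-1}-1$. So no row of $U_s$ is read during $(t_{s-1},t_s]$. By Proposition \ref{prop:walk}, the inner product of each term with $\hat x$ is $\op\norm{\hat x}$.

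\paragraph{The terms \eqref{eq:causal} are small.} Here every $U_j$ has at most $\alpha_0m$ rows. From \eqref{eq:walk},
\[
y_{j+1}=(AA^\top-I)z_j-\frac{|U_j|}mAu_{j-1}.
\]
Apply Lemma \ref{lem:gauss} to the rows $U_j\cup U_{j+1}$. Whp,
\[
\norm{u_j}\le3\norm{z_j}+\alpha_0\norm{u_{j-1}},\qquad\norm{z_{j+1}}\le\rho(2\alpha_0)\norm{z_j}+3\alpha_0\norm{u_{j-1}}.
\]
Starting from $\norm{z_1}\le1$ and $u_0=0$, induction gives $\norm{z_j}\le8^{1-j}$ and $\norm{u_j}\le4\cdot8^{1-j}$. There are $\binom{2\ell-1}\ell\le4^\ell$ terms \eqref{eq:causal}, so their sum has norm at most $32\cdot2^{-\ell}$. \qed

\section{Lower bounds for randomized algorithms}\label{app:lower}
Suppose one of Theorems \ref{thm:ridge}--\ref{thm:lad} fails for a fixed $\chi$, and in Theorem \ref{thm:ridge} a fixed $\epsilon$. Then along a sequence $m\to\infty$ there are algorithms with $o(m^2)$ bits that use fewer reads than claimed and succeed with probability $1/10$. By rescaling the examples and labels, we may normalize $\gamma$, $L$ and $B$ as we please, keeping $\chi$ fixed. The Gaussian instance whp belongs to the classes used below, so we may fix the random string and retain success probability $1/10-o(1)$ over $A$. It therefore suffices to show that deterministic algorithms succeed on this instance with probability $o(1)$.

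We first record that for fixed $i,j\ge1$,
\begin{equation}\label{eq:ortho}
\inner{v_i}{v_j}=\mathbf 1_{i=j}+\op,\qquad\inner{w_i}{w_j}=\mathbf 1_{i=j}+\op .
\end{equation}
Indeed, the polynomials $p_0=1$, $p_1=s$, $p_{r+1}=sp_r-p_{r-1}$ are orthonormal for the semicircle law on $[-2,2]$. By \eqref{eq:cheb}, the inner products in \eqref{eq:ortho} equal $\inner b{\varphi(AA^\top)b}$ with $\varphi(s^2)=p_{2i-1}(s)p_{2j-1}(s)$ and $\varphi(s^2)=p_{2i-2}(s)p_{2j-2}(s)$ respectively. By orthogonal invariance and the Marchenko--Pastur theorem \cite{MP}, for any polynomial $\varphi$ this quantity converges in probability to the semicircle integral of $\varphi(s^2)$.

\subsection{Smooth and strongly convex components}
\begin{proof}[Proof of Theorem \ref{thm:ridge}]
Take $\gamma=2$, $k=\sqrt{\chi/2}$ and $\mu=m\lambda=1/k^2$. Then $x^*=(A^\top A+\mu I)^{-1}v_1$. Let $q\in(0,1)$ solve $q+1/q=2+\mu$, so that $q\ge e^{-1/k}$. Since $A^\top Av_j=v_{j+1}+2v_j+v_{j-1}$,
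\[
(A^\top A+\mu I)\sum_{j=1}^K(-1)^{j-1}q^jv_j=v_1+(-1)^{K-1}\big(q^Kv_{K+1}+q^{K+1}v_K\big).
\]
So this partial sum is within $2q^K/\mu+\op$ of $x^*$. Letting $K$ grow and using \eqref{eq:ortho},
\[
\inner{x^*}{v_j}=(-1)^{j-1}q^j+\op,\qquad\norm{x^*}^2=\frac{q^2}{1-q^2}+\op .
\]

Let $\ell=\lfloor k\log(1/(3\epsilon))\rfloor$. For large $\chi_0$ we have $\ell=\Omega(\sqrt\chi\log(1/\epsilon))$ and $74\cdot2^{-\ell}\le q^{\ell-1}/2$. Suppose that at most $c_0\ell m$ reads are made. Then Theorem \ref{thm:key} applies to every $v_j$ with $j\ge\ell$. On the event of success, $\norm{\hat x}\le2\norm{x^*}$. Projecting onto $v_\ell,\dots,v_K$ gives, for each fixed $K$,
\[
\norm{\hat x-x^*}\ge\Big(\sum_{j=\ell}^Kq^{2j}\Big)^{1/2}-74\cdot2^{-\ell}\norm{x^*}-\op .
\]
As $K$ grows, the right side divided by $\norm{x^*}$ approaches $q^{\ell-1}-74\cdot2^{-\ell}\ge q^{\ell-1}/2\ge3\epsilon/2$. Success thus has probability $o(1)$. Since $m\sqrt\chi=\sqrt{m\gamma/\lambda}$, this proves the first statement.

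For the second, $F(0)-F(x^*)=\inner{x^*}{v_1}/(2m)$ and $F(\hat x)-F(x^*)\ge\mu\norm{\hat x-x^*}^2/(2m)$. Relative suboptimality $\epsilon$ therefore implies
\[
\frac{\norm{\hat x-x^*}^2}{\norm{x^*}^2}\le\epsilon\,\frac{1/q-q}\mu+\op=\epsilon k\sqrt{4+\mu}+\op .
\]
When $\epsilon\le1/\chi$, this is whp at most $4\sqrt\epsilon$. Apply the first statement with $2\epsilon^{1/4}$ in place of $\epsilon$.
\end{proof}

\subsection{Smooth and not strongly convex components}
\begin{proof}[Proof of Theorem \ref{thm:ls}]
Let $K=\lfloor\sqrt\chi/2\rfloor$, $\gamma=2$ and $B=\sqrt K$. Then $\epsilon\le1/(2mK)$. The point $x^\circ=\sum_{j<K}(-1)^{j-1}(1-j/K)v_j$ has $\norm{x^\circ}^2\le K/3+\op$, so it is whp feasible. Using $Av_j=w_{j+1}+w_j$,
\begin{equation}\label{eq:comp}
b-Ax^\circ=\frac1K\sum_{j=1}^K(-1)^{j-1}w_j,\qquad\norm{b-Ax^\circ}^2=\frac1K+\op .
\end{equation}

Now let $\ell\le K$ satisfy $32\cdot2^{-\ell}\sqrt K\le1/4$, and suppose that at most $c_0\ell m$ reads are made. The vector $g=\ell^{-1/2}\sum_{j\le\ell}(-1)^{j-1}w_j$ has
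\[
\norm g=1+\op,\qquad\inner gb=\ell^{-1/2}+\op,\qquad A^\top g=\pm\ell^{-1/2}v_\ell .
\]
Since $\norm{\hat x}\le\sqrt K$, Theorem \ref{thm:key} gives
\begin{equation}\label{eq:test}
\inner g{b-A\hat x}\ge\frac3{4\sqrt\ell}-\op .
\end{equation}
For large $\chi_0$ we may take $\ell=\lfloor K/4\rfloor$. Then $\norm{b-A\hat x}^2\ge9/(4K)-\op$. Comparing with \eqref{eq:comp}, whp $F(\hat x)-F(x^*)>1/(2mK)\ge\epsilon$. Finally, $\ell m=\Omega(\sqrt{m\gamma B^2/\epsilon})$.
\end{proof}

\subsection{Non-smooth components}
\begin{proof}[Proof of Theorem \ref{thm:lad}]
For (a), let $K=\lfloor\sqrt\chi/2\rfloor$, $L=2$ and $B=\sqrt K$. Then $\epsilon\le1/\sqrt{mK}$ and $F(x)=\norm{b-Ax}_1/m$. By \eqref{eq:comp}, $F(x^*)\le(1+\op)/\sqrt{mK}$.

Put $t=1+2\sqrt{\log(16K)}$ and $\ell=\lfloor K/(36t^2)\rfloor$. For large $\chi_0$ we have $\ell=\Omega(\sqrt\chi/\log\chi)$, and \eqref{eq:test} holds for any algorithm with at most $c_0\ell m$ reads.

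The law of $g$ is invariant under rotations that fix $b$. So $g$ can be coupled to lie within $\op$ of a vector with independent coordinates $m^{-1/2}(\ell^{-1/2}+\sqrt{1-1/\ell}\,\zeta_i)$. Let $g'$ be $g$ with its coordinates clipped to $[-t/\sqrt m,t/\sqrt m]$. By the law of large numbers and the bound $\E(|\zeta|-s)_+^2\le e^{-s^2/2}$,
\[
\norm{g-g'}\le e^{-(t-1)^2/4}+\op=\frac1{16K}+\op .
\]
Whp $\norm{b-A\hat x}\le4\sqrt K$, so \eqref{eq:test} yields
\[
\frac t{\sqrt m}\norm{b-A\hat x}_1\ge\inner{g'}{b-A\hat x}\ge\frac1{2\sqrt\ell}-\op .
\]
Hence $F(\hat x)\ge(3-\op)/\sqrt{mK}$, and whp $\hat x$ is not $\epsilon$-suboptimal.

For (b), take examples with $\norm{a_i}\le L/2$. On $\mathcal X$ the regularizer lies in $[0,\epsilon]$ and has Lipschitz constant $\sqrt{2\lambda\epsilon}\le L/2$. The components are therefore $L$-Lipschitz, and an $\epsilon$-suboptimal point is $2\epsilon$-suboptimal for the unregularized problem. That problem falls under (a), with ratio $(L/2)^2B^2/(4m\epsilon^2)=\chi/8$.
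\end{proof}

\end{document}
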